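\documentclass{article}
\usepackage{amsmath}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newenvironment{dfn}{\par\medskip\refstepcounter{thm}\noindent
{\bf Definition \thethm\ }}{\par\medskip}
\newenvironment{proof}{\par\medskip\noindent{\it Proof.\ }}
{\hfill$\square$\par\medskip}
\def\Re{\mathop{\rm Re}}
\def\Im{\mathop{\rm Im}}
\def\spt{\mathop{\rm spt}}
\def\ge{\geqslant}
\def\le{\leqslant}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\M{{\bf M}}
\def\d{{\rm d}}
\def\e{{\rm e}}
\def\pd{\partial}
\def\ep{\epsilon}
\def\an#1{\langle#1\rangle}
\begin{document}
\title{Area-minimizing Lagrangian cones\\ and separation of variables}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
\label{s1}

This paper concerns the singularities that appear when volume is minimized
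among Lagrangian submanifolds of $\C^m$. Schoen and Wolfson \cite{ScWo} found
a family of Lagrangian cones $C_{p,q}$ in $\C^2$ which are critical for this
problem without being minimal surfaces. Gaia, Li and Orriols \cite{GLO} have
recently determined which of them minimize area among Lagrangian {\it discs}.
For competitors of {\it arbitrary topology}, the setting of geometric measure
theory \cite{Orri}, it has to our knowledge remained open whether any of them
is minimizing. We prove that $C_{1,2}$ is. That is, {\it every Lagrangian
integral current in $\C^2$ bounded by the curve
$(\e^{i\theta},\e^{-2i\theta}/\sqrt2)$ has mass at least $3\pi/\sqrt2$, the
area of the cone}. The competitor may have any genus, finite or infinite, and
need not be exact.

The cones $C_{p,q}$ resemble those of Joyce \cite{Joyc}, who builds special Lagrangian
cones from functions of one variable, so that a p.d.e.\ falls apart into
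o.d.e.s linked by conserved quantities. We use a {\it separation of
variables}, into angle and radius, to estimate an unknown surface instead of constructing a special
one.

Section \ref{s2} recalls {\it Lagrangian integral currents}. In \S\ref{s3} we
write the Schoen--Wolfson cones in separated form, review earlier work, and
explain why no calibration can prove our result. The angular half of the
argument is \S\ref{s4}, a sharp inequality for closed curves satisfying a
{\it balancing condition}. The radial half is \S\ref{s5}, where we cut a
competitor along circles whose centres are chosen to make the balancing
condition hold. This proves the main result, Theorem~\ref{main}.

In \S\ref{s6} we deduce that $C_{1,2}\times\R^{m-2}$ is minimizing in $\C^m$
for every $m$, as is its Legendrian lift to the Heisenberg group. We also
obtain a conjecture from incompressible elasticity studied by Bevan
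\cite{Beva}, that the {\it double-covering map} has least Dirichlet energy
among area-preserving maps with its boundary values. Our proof does not
extend to the cones $C_{p,p+1}$ with $p\ge2$, and we close by discussing them.

\section{Lagrangian currents in $\C^m$}
\label{s2}

Our reference for currents is Federer \cite{Fede}. In particular, integral
currents have compact support. We write $\M(T)$ for the mass of $T$,
$\Vert T\Vert$ for its mass measure, and $\vec T$ for its oriented tangent
plane, regarded as a unit simple multivector.

\begin{dfn} Give $\C^m$ its Euclidean metric and the forms
\[
\omega=\tfrac i2\textstyle\sum_{j=1}^m\d z_j\wedge\d\bar z_j
\qquad\text{and}\qquad\Omega=\d z_1\wedge\cdots\wedge\d z_m.
\]
An integral $m$-current $T$ in $\C^m$ is {\it Lagrangian} if $\omega$ vanishes
on almost every tangent plane of $T$, or equivalently if
$T(\omega\wedge\psi)=0$ for all $(m-2)$-forms $\psi$. It is {\it
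Lagrangian-minimizing} if also $\M(T)\le\M(T')$ for every Lagrangian integral
current $T'$ with $\pd T'=\pd T$.
\end{dfn}

Every compact oriented immersed Lagrangian with boundary defines a Lagrangian
integral current, whose mass is at most its volume. The {\it special
Lagrangian} currents, those calibrated by $\Re\Omega$, are
Lagrangian-minimizing because they minimize mass among all currents
\cite{HaLa}.

We shall need to approximate currents by polyhedra, which are not required to
be Lagrangian.

\begin{prop} Let\/ $T$ be an integral\/ $2$-current in $\C^2$, and\/ $W$ a
closed set disjoint from $\spt\pd T$. Then there are integral polyhedral
chains $P_n$, supported in a fixed compact set, such that\/ $\spt\pd P_n$ is
disjoint from $W$, each face of\/ $P_n$ projects injectively to the
$z_1$-plane, and
\begin{equation}
\int F(x,\vec P_n)\,\d\Vert P_n\Vert\longrightarrow
\int F(x,\vec T)\,\d\Vert T\Vert
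\label{conv}
\end{equation}
for every continuous function $F$ of a point and an oriented\/ $2$-plane.
\label{approx}
\end{prop}

\begin{proof} For $\delta>0$, the approximation theorem \cite[4.2.20]{Fede}
gives an integral polyhedral chain $P$ supported within $\delta$ of $\spt T$,
and a $C^1$ diffeomorphism $f$ with Lipschitz constant at most $1+\delta$
which moves points by at most $\delta$, such that
$\M(P-f_\#T)+\M(\pd P-f_\#\pd T)\le\delta$.

Write $\pd P$ as a sum of closed polygons, without cancellation. Their total
length outside the $\delta$-neighbourhood of $\spt\pd T$ is at most $\delta$.
So for small $\delta$ the polygons which meet $W$ miss that neighbourhood,
and have total length at most $\delta$. Remove them by subtracting from $P$
the cone on each from one of its vertices. These cones have total mass at
most $\delta^2$. A small generic rotation of $\R^4$ then makes every face
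project injectively.

As $\delta\to0$ the resulting chains converge weakly to $T$, and their masses
converge to $\M(T)$. These are the hypotheses of Reshetnyak's continuity
theorem \cite[Th.~2.39]{AFP}, whose conclusion is \eqref{conv}.
\end{proof}

\section{The Schoen--Wolfson cones}
\label{s3}

\subsection{Cones in separated form}
\label{s31}

In \cite[\S5, \S7]{Joyc} each complex coordinate of a Lagrangian is a product
of functions of one variable. For coprime positive integers $p,q$, consider
the map of this kind
\[
\Phi(r,\theta)=\bigl(x_1(r)\,\e^{ip\theta},\,x_2(r)\,\e^{-iq\theta}\bigr).
\]
Then $\Phi^*\omega=0$ exactly when $p|x_1|^2-q|x_2|^2$ is independent of $r$.
The choice $x_1=r$, $x_2=r\sqrt{p/q}$ for $r\ge0$ gives the {\it
Schoen--Wolfson cone} $C_{p,q}$. The angular factors are of the type in
\cite[\S5.4(a)]{Joyc}, except that their frequencies need not sum to zero. As
a result $\Omega$ has phase $(p-q)\theta$ on $C_{p,q}$, up to a constant, and
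the cone is not minimal if $p\ne q$.

\subsection{Which cones are minimizing?}
\label{s32}

Schoen and Wolfson \cite{ScWo} minimized area among Lagrangian maps from a
surface, and showed that minimizers are branched immersions away from
finitely many points modelled on the $C_{p,q}$. Wolfson \cite{Wolf} proved
that such points really occur in some K3 surfaces. By \cite[\S7]{ScWo}, a
nonflat $C_{p,q}$ is stable under Hamiltonian variations exactly when
$|p-q|=1$, and its multiple covers are always unstable.

Schoen and Wolfson conjectured that $C_{1,2}$ is minimizing and that the other
nonflat cones are not; see Lee and Wang \cite{LeWa}. Gaia, Li and Orriols
\cite{GLO} proved that every $C_{p,p+1}$ minimizes area among Lagrangian
discs. So for discs the first half of the conjecture is true and the second
is false.

Orriols \cite{Orri} developed an existence and partial regularity theory for
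minimizing Legendrian currents in all dimensions, and noted that it was not
known which of the cones are minimizing. For currents a theorem about discs
does not decide this, since adding handles might save area. Nor is the usual
tool available. A closed form which was at most the area form on Lagrangian
planes, with equality along $C_{1,2}$, would prove that the double cover of
$C_{1,2}$ is minimizing too, and this is unstable. So the argument has to use
the fact that the boundary has multiplicity one.

\subsection{Separating the variables of a competitor}
\label{s33}

Until the end of \S\ref{s5} we use the coordinates $z=z_1$ and $w=\bar z_2$ on
$\C^2$, and the forms
\[
\alpha=\tfrac i2\,\d z\wedge\d\bar z,\qquad
\beta=\tfrac i2\,\d w\wedge\d\bar w,\qquad
\Theta=-i\,\d\bar z\wedge\d w=-i\bar\Omega.
\]
Then $\omega=\alpha-\beta$. On an oriented 2-plane $\xi$ we have
$|\Theta(\xi)|\le1$ by Hadamard's inequality and $(\alpha+\beta)(\xi)\le1$ by
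Wirtinger's inequality. Hence $2\alpha(\xi)\le1$ when $\xi$ is Lagrangian.

The cone $C_{1,2}$ is the graph $w=z^2/(\sqrt2|z|)$, which we orient by
$\alpha$. Write $C(R)$ for the part with $|z|\le R$. On the cone,
\begin{equation}
\text{the area form is }\ \frac3{\sqrt2}\,\alpha,\qquad\text{and}\qquad
\Theta=\frac3{\sqrt2}\,\frac z{|z|}\,\alpha.
\label{cone}
\end{equation}

A competitor is not a product, but it is still swept out by the closed curves
lying over the circles $|z-c|=r$. The conserved quantity of \S\ref{s31}
survives: each curve encloses equal signed areas in the $z$-plane and the
$w$-plane. We shall define an excess $E(r,c)$, which at $(1,0)$ measures the
area of the competitor minus that of the cone, and whose first derivatives
are integrals along a single curve. In place of o.d.e.s in $\theta$ and $r$
we get an inequality on each curve and a differential inequality in $r$.

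The inequality on a curve can fail in one Fourier mode, which we control by
minimizing $E$ over the centre $c$. Spending a symmetry to remove a low mode
is in the spirit of Hersch \cite{Hers}. The quadratic form we use is a
variant of the one in Hurwitz's proof of the isoperimetric inequality
\cite{Hurw}, and we apply to it the reversed Cauchy--Schwarz inequality
familiar from Minkowski's theory of mixed areas.

\section{An inequality for closed curves}
\label{s4}

For $Z\in\C$, $J\in\R$ and $\rho>0$ with $|Z|\le\rho$, define
\begin{equation}
G(Z,J,\rho)=\kappa\Bigl(\frac{\Re Z}\rho\Bigr)
\Bigl(\rho+\frac{J^2}\rho\Bigr),
\quad\text{where}\quad\kappa(x)=\sqrt{8+x^2}-x.
\label{G}
\end{equation}
Then $G$ is homogeneous of degree one, and $2\le\kappa\le4$ on $[-1,1]$. Its
geometric meaning will appear in \S\ref{s51}.

Let $\Gamma$ be a finite disjoint union of circles $\R/\ell_j\Z$, with
coordinate $t$. We write $f'=\d f/\d t$ and
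$\an f=\frac1{2\pi}\int_\Gamma f\,\d t$.

\begin{prop} Let\/ $\phi,w:\Gamma\to\C$ be Lipschitz with\/ $|\phi|=1$, and
define $J,Z$ by
\[
\phi'=i\phi J\qquad\text{and}\qquad w'=i\phi^2Z.
\]
Let\/ $\rho,K$ be bounded measurable functions on $\Gamma$ with\/
$\inf\rho>0$, $|Z|\le\rho$ and\/ $K\ge G(Z,J,\rho)$. Put\/ $u=\an{\Re Z}$.
Suppose that
\begin{equation}
\an J=1,\qquad\an{\Im(\bar ww')}\ge1,\qquad u\ge1.05,
\label{hyp}
\end{equation}
and that the balancing condition
\begin{equation}
\an{\phi\,(K+Z)}=0
\label{bal}
\end{equation}
holds. Then $\an K+\frac12u\ge7/\sqrt2$.
\label{curve}
\end{prop}

Equality holds for the boundary of $C(1)$, where $J=1$, $Z=\rho=\sqrt2$ and
$K=3\sqrt2$.

\begin{proof} The statement is unchanged by reparametrizing $\Gamma$, if
$J,Z,\rho,K$ are all transformed as densities. So we may assume that $\Gamma$
has total length $2\pi$ and that $\rho$ is a constant $L$. Then
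$\an{\,\cdot\,}$ is an average, and $L\ge u\ge1.05$. Define functions
\[
x=\frac{\Re Z}L,\qquad R=\sqrt{8+x^2},\qquad v=J-1,\qquad
H=K-2L-\frac{2J^2}L,
\]
so that $\an v=0$ and $H\ge(\kappa(x)-2)L\ge0$. Define nonnegative numbers
\[
y=\an{v^2},\qquad Y=\frac{2y}L,\qquad h=\an H,\qquad
M=Y+h=\an K-2L-\frac2L.
\]
Suppose for a contradiction that
\begin{equation}
2\an K+u<7\sqrt2.
\label{viol}
\end{equation}

\noindent{\it Step 1: an upper bound for $M$.} We have
$\kappa J^2/L\ge2\sqrt2J-2L/\kappa$ and $1/\kappa=(R+x)/8$. Also $3R\ge8+x$ by
Cauchy--Schwarz. Therefore
\[
K+\Re Z\ge\Bigl(\kappa-\frac2\kappa+x\Bigr)L+2\sqrt2J
=\frac{3R-x}4\,L+2\sqrt2J\ge2L+2\sqrt2J.
\]
Averaging and subtracting from \eqref{viol} gives $\an K<5\sqrt2-2L$, so that
\begin{equation}
0\le M<\frac{(\sqrt2-L)(4L-\sqrt2)}L.
\label{M1}
\end{equation}
Hence $L<\sqrt2$. Put $s=\sqrt{2-L^2}>0$. We claim that
\begin{equation}
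M<0.54\,s.
\label{M2}
\end{equation}

If $s\le\frac12$ then $L>1.32$. The right hand side of \eqref{M1} is $s^2$
times $(4L-\sqrt2)/(L^2+\sqrt2L)$. This fraction is decreasing for
$L\ge1.32$, and is less than $1.08$ at $L=1.32$. So $M<1.08s^2\le0.54s$.

If $s\ge\frac12$ then $1.05\le L\le\sqrt7/2$. From \eqref{viol} and $u\ge1.05$
we get $\an K<4.425$. As $2/L\ge3-\frac98L$, this gives $M<1.425-\frac78L$.
Since $s$ is concave in $L$, it is enough to compare this linear function
with $0.54s$ at the two endpoints. At $L=1.05$ the values are $0.506\ldots$
and $0.511\ldots$, and at $L=\sqrt7/2$ they are $0.267\ldots$ and $0.27$. This
proves \eqref{M2}. In particular $y\le LM/2<1$.
\medskip

\noindent{\it Step 2: a form with one positive direction.} Consider the
Hermitian form
\[
B(f,g)=\an{-2if'\bar g-f'\bar g'}
\]
on Lipschitz functions $\Gamma\to\C$. It is diagonal in the Fourier modes
$\e^{ikt}$, $k\in(2\pi/\ell_j)\Z$, of the components of $\Gamma$, and its sign
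on such a mode is that of $2k-k^2$. This is positive only when
$k=2\pi/\ell_j$ and $\ell_j>\pi$. As $\sum\ell_j=2\pi$, there is at most one
such mode. So $B$ is not positive definite on any complex 2-dimensional
space. But \eqref{hyp} gives
\[
B(w,w)\ge2-L^2=s^2\qquad\text{and}\qquad B(\phi,\phi)=1-y>0.
\]
The Gram determinant of $w,\phi$ therefore cannot be positive, and
\begin{equation}
|B(w,\phi)|\ge s\sqrt{1-y}.
\label{low}
\end{equation}

\noindent{\it Step 3: the balancing condition.} By \eqref{bal},
\[
B(w,\phi)=\an{\phi Z(2-J)}=-\an{\phi\,(K+vZ)}.
\]
Since $\an{\phi J}=-i\an{\phi'}=0$, we may subtract $(2L+2/L)J$ from $K$ here.
This yields
\begin{equation}
B(w,\phi)=-\an{\phi\,(H+vU)},\quad\text{where}\quad U=Z+\frac{2J}L-2L.
\label{BU}
\end{equation}
Write $\delta=1-x$. As $|Z|\le L$ we have
\[
|U|^2\le\Bigl(\frac{2J}L-L\Bigr)^2+4\delta\,(L^2-J).
\]
To bound the last term, observe that
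\begin{gather*}
\kappa(x)-2=\delta-\frac{1-x^2}{3+R}\ge\delta-\frac{1-x^2}4,\\
\delta J+\frac{v^2}2\ge\delta-\frac{\delta^2}2=\frac{1-x^2}2
\ge L^2\,\frac{1-x^2}4.
\end{gather*}
Together these give
$\delta(L^2-J)\le L^2(\kappa-2)+\frac12v^2\le LH+\frac12v^2$. Hence
\begin{equation}
\an{|U|^2}\le\frac{s^4}{L^2}+\Bigl(\frac4{L^2}+2\Bigr)y+4Lh.
\label{U}
\end{equation}

\noindent{\it Step 4: the contradiction.} Equations \eqref{low} and \eqref{BU}
show that $s\sqrt{1-y}\le h+\sqrt{y\an{|U|^2}}$. Now $s$ is the length of the
vector $(s\sqrt{1-y},s\sqrt y)$, so the triangle inequality in $\R^2$ gives
\[
0<s-h\le\sqrt{y\,\bigl(\an{|U|^2}+s^2\bigr)}.
\]
Square this, and use \eqref{U}, $y=LY/2$ and $s^2+L^2=2$. The result is
\[
(s-h)^2\le Y\Bigl(\frac{s^2}L+\Bigl(1+\frac{L^2}2\Bigr)Y+2L^2h\Bigr).
\]
Put $N=s-M$, so that $N>0.46s$ by \eqref{M2}. Substituting $h=M-Y$ we find
\[
N^2+\tfrac32L^2Y^2\le Y\Bigl(\frac{s^2}L+2L^2M-2N\Bigr).
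\]
Thus $Y>0$. The left hand side is at least $\sqrt6\,LNY$, so
$(2+\sqrt6L)N\le s^2/L+2L^2M$. Divide by $s$, and use \eqref{M2} and
$1.8s\le s^2+0.81=2.81-L^2$. We obtain
\[
\frac{2.81-L^2}{1.8L}+1.08L^2-0.46\,(2+\sqrt6L)>0.
\]
However, the left hand side is a convex function of $L$, equal to
$-0.008\ldots$ at $L=1.05$ and to $-0.035\ldots$ at $L=\sqrt2$. So it is
negative on $[1.05,\sqrt2]$, a contradiction.
\end{proof}

\section{The cone $C_{1,2}$ is minimizing}
\label{s5}

\subsection{An inequality for Lagrangian planes}
\label{s51}

Let $\xi$ be an oriented 2-plane in $\C^2$ and $\phi$ a unit complex number.
Put $\nu=\Re(\bar\phi\,\d z)$, and let $\xi_\phi$ be the vector in $\xi$ with
$\psi(\xi_\phi)=(\nu\wedge\psi)(\xi)$ for all 1-forms $\psi$. When a surface
with tangent plane $\xi$ is cut off over a circle in the $z$-plane with
outward normal $\phi$, the vector $\xi_\phi$ points along the oriented
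boundary. Define $Z(\xi,\phi)\in\C$ by the second of the equations
\begin{equation}
\d z(\xi_\phi)=i\phi\,\alpha(\xi),\qquad
\d w(\xi_\phi)=i\phi^2Z(\xi,\phi).
\label{slice}
\end{equation}

\begin{prop} Let\/ $\xi$ be Lagrangian, and write $Z=Z(\xi,\phi)$ and\/
$J=\alpha(\xi)$. Then for all\/ $\ep>0$,
\[
G(Z,J,|Z|+\ep)+\Re\bigl(\bar\phi\,\Theta(\xi)\bigr)\le3+3\ep.
\]
\label{point}
\end{prop}

\begin{proof} Choose an oriented orthonormal basis $e_1,e_2$ of $\xi$ with
$\nu(e_2)=0$. Since $\xi$ is Lagrangian, the matrix $(\d z_j(e_k))$ is
unitary. So there are real $b_1,b_2,b_3,\mu$ with $b_1^2+b_2^2+b_3^2=1$ and
\begin{align*}
\d z(e_1)&=\phi\,(b_1+ib_2),&\d z(e_2)&=i\phi\,b_3,\\
\d w(e_1)&=\e^{i\mu}\phi^2\,b_3,&\d w(e_2)&=i\e^{i\mu}\phi^2\,(b_1+ib_2).
\end{align*}
Then $\xi_\phi=b_1e_2$, and
\[
\bar\phi\,\Theta(\xi)=\e^{i\mu},\qquad J=b_1b_3,\qquad
Z=\e^{i\mu}b_1(b_1+ib_2).
\]
If $b_1=0$ then $Z=J=0$ and $G=\sqrt8\,\ep$, so the result holds.

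Otherwise write $b_1(b_1+ib_2)=|Z|\e^{i\chi}$ and $\vartheta=\mu+\chi$. Then
$Z=|Z|\e^{i\vartheta}$ and $|Z|+J^2/|Z|=b_1^2/|Z|=\cos\chi$. Hence
\[
G(Z,J,|Z|)+\cos\mu
=\sqrt{8+\cos^2\vartheta}\,\cos\chi+\sin\vartheta\sin\chi\le3
\]
by Cauchy--Schwarz. Finally, with $X=\Re Z$ we have
\[
G(Z,J,\rho)=\sqrt{8\rho^2+X^2}-X+\frac{8J^2}{\sqrt{8\rho^2+X^2}+X},
\]
so $\pd G/\pd\rho\le\sqrt8<3$.
\end{proof}

Fix $\ep>0$. For {\it every} oriented 2-plane $\xi$, let $A(\xi)$ be the
largest of the three numbers $1$, $2\alpha(\xi)$ and
\[
\max_{|\phi|=1}\,\tfrac13\Bigl[G\bigl(Z(\xi,\phi),\alpha(\xi),
|Z(\xi,\phi)|+\ep\bigr)+\Re\bigl(\bar\phi\,\Theta(\xi)\bigr)\Bigr].
\]
Then $A$ is continuous, and Proposition \ref{point} shows that
\begin{equation}
1\le A(\xi)\le1+\ep\quad\text{when $\xi$ is Lagrangian.}
\label{A}
\end{equation}
It will replace the area integrand on chains which are not Lagrangian.

\subsection{The radial inequality}
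\label{s52}

Let $P$ be an integral polyhedral 2-chain whose faces project injectively to
the $z$-plane, with $\spt\pd P$ disjoint from $\{|z|\le3\}$. The projection of
$P$ then has constant multiplicity on the disc $|z|\le3$, and we suppose this
is $1$. For $0<r\le1$ and $|c|\le2$ let $P_{r,c}$ be the part of $P$ with
$|z-c|<r$, and define the {\it excess}
\begin{equation}
E_P(r,c)=\int\Bigl[3A(\vec P)-\Re\Bigl(\frac{\bar z-\bar c}r\,
\Theta(\vec P)\Bigr)\Bigr]\d\Vert P_{r,c}\Vert-\frac{7\pi r^2}{\sqrt2}.
\label{E}
\end{equation}
It extends continuously by $E_P(0,c)=0$. The failure of $P$ to be Lagrangian
is measured by $\eta(P)=\int|\omega(\vec P)|\,\d\Vert P\Vert$.

\begin{prop} For such a chain $P$, let\/ $b(P)$ be the minimum of\/
$E_P(r,c)$ over $0\le r\le1$ and\/ $|c|=2$. Then
\[
E_P(1,0)\ge b(P)-21\sqrt{\eta(P)}.
\]
\label{radial}
\end{prop}

\begin{proof} We first compute the derivatives of $E=E_P$. The cycle
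$\pd P_{r,c}$ consists of finitely many arcs, each lying in a face of $P$
over an arc of the circle $|z-c|=r$. Repeat them according to multiplicity,
and join them into closed curves. On these curves put $\phi=(z-c)/r$ and
$\hat w=w/r$. Parametrize each arc with velocity $r\xi_\phi$, where $\xi$ is
the tangent plane of its face, and call the parameter space $\Gamma$. By
\eqref{slice} we have $\phi'=i\phi J$ and $\hat w'=i\phi^2Z$, with
$J=\alpha(\xi)$ and $Z=Z(\xi,\phi)$. Set
\[
\rho=|Z|+\ep\qquad\text{and}\qquad
K=3A(\xi)-\Re\bigl(\bar\phi\,\Theta(\xi)\bigr).
\]
Then $K\ge G(Z,J,\rho)$ by the definition of $A$, and $\an J=1$ because the
projection has multiplicity one. Stokes' theorem gives
\begin{equation}
P_{r,c}(\Theta)=2\pi r^2\an{\phi Z},\qquad
P_{r,c}\bigl((\bar z-\bar c)\Theta\bigr)=\pi r^3\an Z.
\label{stokes}
\end{equation}
Since $P_{r,c}(\alpha)=\pi r^2$ and $\beta=\alpha-\omega$, it also gives
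\begin{equation}
\an{\Im(\bar{\hat w}\hat w')}=\frac{P_{r,c}(\beta)}{\pi r^2}
\ge1-\frac{\eta(P)}{\pi r^2}.
\label{area}
\end{equation}

Each face contributes to \eqref{E} the integral of a smooth function over the
intersection of the disc $|z-c|<r$ with a polygon in the $z$-plane, with the
constant weight $|\alpha(\xi)|^{-1}$. A circle meets the boundary of a
polygon in finitely many points, so $E$ is $C^1$ for $r>0$. On each arc
$|\alpha(\xi)|^{-1}|\d z|=r\,\d t$. Differentiating both the domain and the
integrand and using \eqref{stokes}, we find that
\begin{equation}
\frac{\pd E}{\pd r}=2\pi r\Bigl(\an K+\frac u2-\frac7{\sqrt2}\Bigr),\qquad
\frac{\pd E}{\pd c_1}+i\frac{\pd E}{\pd c_2}=2\pi r\,\an{\phi\,(K+Z)},
\label{dE}
\end{equation}
where $u=\an{\Re Z}$ and $c=c_1+ic_2$.

Now suppose that at some point $E<0$ and $\pd E/\pd c_1=\pd E/\pd c_2=0$. We
claim that at this point
\begin{equation}
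\frac{\pd E}{\pd r}\ge-21\sqrt{\eta(P)}.
\label{claim}
\end{equation}
The balancing condition \eqref{bal} holds by \eqref{dE}. As $A\ge2\alpha$,
equations \eqref{E} and \eqref{stokes} give $0>E\ge\pi r^2(6-u-7/\sqrt2)$, so
$u>6-7/\sqrt2>1.05$.

To make up the shortfall in \eqref{area}, define $\sigma\ge0$ by
$2\sigma^2=\eta(P)/(\pi r^2)$. If $\sigma>0$, add to $\Gamma$ two copies of
$\R/2\pi\Z$, with $\phi=1$ on one and $\phi=-1$ on the other. On both take
$\hat w=\sigma\e^{it}$, $\rho=\sigma$ and $K=4\sigma$. There $J=0$,
$Z=\sigma\e^{it}$ and $K\ge G(Z,J,\rho)$. The new circles do not change
$\an J$, $u$ or $\an{\phi(K+Z)}$. They increase
$\an{\Im(\bar{\hat w}\hat w')}$ by $2\sigma^2$ and $\an K$ by $8\sigma$.
Proposition \ref{curve} now applies to $\phi$ and $\hat w$, and by \eqref{dE}
it gives $\pd E/\pd r\ge-16\pi r\sigma=-8\sqrt{2\pi\eta(P)}$. This proves
\eqref{claim}.

Let $\lambda>21\sqrt{\eta(P)}$, and take a minimum point of $E+\lambda r$ on
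the compact set $0\le r\le1$, $|c|\le2$. Note that $b(P)\le0$, as $E(0,c)=0$.
If the minimum value were less than $b(P)$, then at that point we would have
$r>0$, $|c|<2$ and $E<0$. The derivatives in $c$ would vanish there, and
$\pd E/\pd r+\lambda\le0$, contradicting \eqref{claim}. Hence
$E(1,0)+\lambda\ge b(P)$, and the proposition follows.
\end{proof}

\subsection{The main theorem}
\label{s53}

\begin{thm} Let\/ $T_0$ be a Lagrangian integral current in $\C^2$ with\/
$\pd T_0=\pd C(1)$. Then
\[
\M(T_0)\ge\M\bigl(C(1)\bigr)=\frac{3\pi}{\sqrt2}.
\]
Thus $C(R)$ is Lagrangian-minimizing for every $R>0$.
\label{main}
\end{thm}

\begin{proof} Dilate $T_0$ by a factor $r_0>0$ so small that its support lies
in $\{|z|<\frac12\}$, and add $C(4)-C(r_0)$. This gives a Lagrangian integral
current $T$ with $\pd T=\pd C(4)$, which agrees with $C(4)$ where
$|z|\ge\frac12$. Let $T'$ be the part of $T$ with $|z|<1$. Then
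$\pd T'=\pd C(1)$ and
\[
\M(T')\le r_0^2\,\M(T_0)+(1-r_0^2)\,\frac{3\pi}{\sqrt2}.
\]
So it is enough to show that $\M(T')\ge3\pi/\sqrt2$.

Fix $\ep>0$, and define $E_T(r,c)$ by \eqref{E} with $T$ in place of $P$. If
$|c|=2$ and $r\le1$ then $T$ is the cone over the disc $|z-c|<r$. The mean of
$|z-c|/r$ on this disc is $\frac23$, so \eqref{cone} and $A\ge1$ give
\begin{equation}
E_T(r,c)\ge\pi r^2\Bigl(\frac3{\sqrt2}\Bigl(3-\frac23\Bigr)
-\frac7{\sqrt2}\Bigr)=0.
\label{side}
\end{equation}

Let $P_n$ be given by Proposition \ref{approx}, with $W=\{|z|\le3\}$. The
multiplicity of the projection of $P_n$ on $|z|\le3$ is an integer tending to
$1$, so Proposition \ref{radial} applies for large $n$. As $T$ is Lagrangian,
\eqref{conv} shows that $\eta(P_n)\to0$.

The measure $\Vert T\Vert$ gives no mass to the cylinder over any circle in
$\{|z|\ge1\}$. So \eqref{conv} also implies that $E_{P_n}(1,0)\to E_T(1,0)$,
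and that $E_{P_n}(r_n,c_n)\to E_T(r,c)$ whenever $(r_n,c_n)\to(r,c)$ with
$r>0$ and $|c|=2$. If instead $r_n\to0$, then
$E_{P_n}(r_n,c_n)\ge-7\pi r_n^2/\sqrt2\to0$, as the integrand in \eqref{E} is
positive. With \eqref{side} this shows that $\liminf b(P_n)\ge0$. Hence
$E_T(1,0)\ge0$ by Proposition \ref{radial}.

The form $\bar z\,\Theta$ is exact, so
$T'(\bar z\,\Theta)=C(1)(\bar z\,\Theta)=2\pi/\sqrt2$ by \eqref{cone}. Using
\eqref{A} we conclude that
\[
0\le E_T(1,0)\le3(1+\ep)\,\M(T')-\frac{2\pi}{\sqrt2}-\frac{7\pi}{\sqrt2}.
\]
Letting $\ep\to0$ proves the inequality. The last statement follows by
dilation.
\end{proof}

Three features of the proof are worth recording.
\begin{itemize}
\item[(a)] The topology of $T_0$ enters only through the number of components
of $\Gamma$, and Proposition \ref{curve} allows any number. This is why
handles cause no trouble.
\item[(b)] We only use the total area enclosed by all the components of
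$\Gamma$, so $T_0$ does not have to be exact.
\item[(c)] Multiplicity one is used in Step 2 of Proposition \ref{curve}. For
the double cover $\Gamma$ would have length $4\pi$, and $B$ could have three
positive directions, against one complex balancing condition.
\end{itemize}

\section{Extension to higher dimensions, and applications}
\label{s6}

Slices of a Lagrangian in $\C^m$ can have any genus, even when the Lagrangian
is a ball. So the next result depends on the absence of topological
hypotheses in Theorem \ref{main}.

\begin{thm} Let\/ $m\ge3$ and\/ $R>0$, and let\/ $Q$ be a cube in
$\R^{m-2}\subset\C^{m-2}$. Then $C(R)\times Q$ is Lagrangian-minimizing in
$\C^m$.
\label{product}
\end{thm}

\begin{proof} Let $T$ be a Lagrangian integral current with
$\pd T=\pd(C(R)\times Q)$. Put $f=(\Re z_3,\ldots,\Re z_m)$, and let
$\Pi:\C^m\to\C^2$ be the projection to $(z_1,z_2)$. By the theory of slicing
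\cite[\S4.3]{Fede}, for almost every $x\in Q$ the slice $T_x$ of $T$ by $f=x$
is an integral 2-current with boundary $\pd C(R)\times\{x\}$. Its tangent
planes lie in those of $T$ and in the kernel of $\d f$, and
$\int_Q\M(T_x)\,\d x\le\M(T)$.

On the kernel of $\d f$, the symplectic form of $\C^m$ is the pull-back by
$\Pi$ of that of $\C^2$. So $\Pi_\#T_x$ is a Lagrangian integral current with
boundary $\pd C(R)$. Theorem \ref{main} gives
$\M(T_x)\ge\M(\Pi_\#T_x)\ge\M(C(R))$, and we integrate over $Q$.
\end{proof}

Thus in every dimension $m\ge2$ there are Lagrangian-minimizing currents with
a singular set of codimension two, around which the phase of $\Omega$ winds
once.

\subsection{Legendrian currents}
\label{s61}

The {\it Heisenberg group} is $\C^m\times\R$ with the contact form
$\gamma=\d\tau-\frac12\sum_j\Im(\bar z_j\,\d z_j)$, where $\tau$ is the
coordinate on $\R$. An integral $m$-current is {\it Legendrian} if $\gamma$
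and $\d\gamma$ vanish on its tangent planes, and its mass is measured with
the metric pulled back from $\C^m$. This is the setting of the Plateau
problem in \cite{Orri}.

\begin{cor} The currents $C(R)\times\{0\}$ for $m=2$, and\/
$C(R)\times Q\times\{0\}$ for $m\ge3$, have least mass among Legendrian
integral currents with the same boundary.
\end{cor}

\begin{proof} They are Legendrian, since $\sum_j\Im(\bar z_j\,\d z_j)$
vanishes on a Lagrangian cone. Projection to $\C^m$ preserves their mass, and
takes any Legendrian competitor to a Lagrangian competitor of no greater
mass. Now apply Theorems \ref{main} and \ref{product}.
\end{proof}

\subsection{The double-covering map}
\label{s62}

Let $D$ be the unit disc. The area-preserving map $f_0(z)=z^2/(\sqrt2|z|)$ is
known in elasticity as the {\it double-covering map}. It is Lipschitz but not
$C^1$. Bevan \cite{Beva} examined the conjecture that it minimizes the
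Dirichlet energy under the incompressibility constraint, and proved partial
results. The conjecture is true.

\begin{cor} Suppose $f\in W^{1,2}(D,\C)$ has $\det\nabla f=1$ almost
everywhere and\/ $f=f_0$ on $\pd D$. Then
$\int_D|\nabla f|^2\ge\int_D|\nabla f_0|^2=5\pi/2$.
\end{cor}

\begin{proof} Extend $f$ by $f_0$ outside $D$. A planar $W^{1,2}_{\rm loc}$
map with positive Jacobian is continuous \cite{VoGo}, so $f$ is bounded on
$D$. Its graph $w=f(z)$ over $D$ is thus an integer rectifiable current with
compact support. By the area formula its mass is
$\int_D\sqrt{2+|\nabla f|^2}$. Approximating $f-f_0$ in $W^{1,2}$ by smooth
functions compactly supported in $D$ shows that its boundary is $\pd C(1)$.
It is Lagrangian, since $\det\nabla f=1$ says that $\alpha=\beta$ on it.
Theorem \ref{main} and Cauchy--Schwarz give
\[
\frac{9\pi^2}2\le\Bigl(\int_D\sqrt{2+|\nabla f|^2}\Bigr)^2
\le\pi\int_D\bigl(2+|\nabla f|^2\bigr).
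\]
So $\int_D|\nabla f|^2\ge5\pi/2$, and $|\nabla f_0|^2=\frac52$ by
\eqref{cone}.
\end{proof}

The competitors here are discs, so this corollary, unlike the preceding
results, should also be obtainable from \cite{GLO}.

\subsection{Conclusion: the remaining cones}
\label{s63}

We have not shown that $C(1)$ is the only minimizer with its boundary, and we
have not decided whether $C_{p,p+1}$ is Lagrangian-minimizing when $p\ge2$.
For the second question the natural replacement for $\bar z\,\Theta$ is
$\bar z^{1/p}\,\Theta$. This is single-valued on the cone, but not on a
general competitor. One would need a single-valued substitute, presumably
depending on $w$, and then a balancing condition for translations of $w$ as
well as of $z$. By \cite{GLO}, a competitor with less area than one of these
cones, if there is one, cannot be a disc.

\end{document}
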